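\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RG}{R\Gamma_c}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}\newcommand{\bP}{\mathbf P}
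\newcommand{\bB}{\mathbf B}\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}
\newcommand{\bA}{\mathbf A}\newcommand{\bJ}{\mathbf J}
\newcommand{\bv}{\mathbf v}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}

\begin{document}

\title{Puig's finiteness conjecture for source algebras of blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We reduce Puig's finiteness conjecture to a bound for blocks of quasisimple groups acted on by a $p$-group, and then prove that bound. Thus, for every prime $p$ and every finite $p$-group $P$, the blocks with defect group $P$ have only finitely many source algebras.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and a complete discrete valuation ring $\cO$ of characteristic zero whose residue field $k$ is algebraically closed of characteristic $p$. A source algebra of a block $B$ with defect group $P$ is an interior $P$-algebra $iBi$, where $i$ is a primitive idempotent of $B^P$ with $\Br_P(i)\neq0$. The subject of this paper is:

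\begin{con}[Puig]\label{puig}
For each finite $p$-group $P$, only finitely many isomorphism classes of interior $P$-algebras occur as source algebras of blocks of finite groups over $\cO$ with defect group $P$.
\end{con}

A block is Morita equivalent to its source algebra, so this implies Donovan's conjecture, which asks only for finitely many Morita equivalence classes. Eaton and Livesey~\cite{EL} proved Donovan's conjecture over $k$ for abelian $2$-groups, and this was lifted to $\cO$ in~\cite{EEL}. Proofs of Donovan's conjecture for all $p$-groups have recently been announced by OpenAI~\cite{OA1,OA2}. Morita finiteness does not control source algebras. For instance, all nilpotent blocks with defect group $P$ are Morita equivalent, while their source algebras involve an endopermutation module that the Morita class does not see. Conjecture~\ref{puig} was known for $P$ cyclic~\cite{Li96} or a Klein four group~\cite{CEKL}, and for particular families such as the symmetric groups and their double covers~\cite{Pu94,Ke96}. See~\cite{KLTY} for a recent account.

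The arguments of~\cite{EL,OA1} treat Cartan invariants and fields of definition separately. We instead bound a single number, the dimension of a source algebra, which suffices by a theorem of Puig. For a $p$-group $Q$ acting on a group and fixing a block $b$, we define a relative version $\sigma_Q(b)$ of this number, and obtain the following reduction.

\begin{thm}\label{reduce}
Suppose that $\sigma_Q(b)$ is bounded in terms of $|Q|$ and the defect of $b$, for all blocks $b$ of quasisimple groups with centre of order prime to $p$ and all $p$-groups $Q$ of automorphisms fixing $b$. Then the dimension of a source algebra of any block is bounded in terms of its defect, and Conjecture~\ref{puig} holds.
\end{thm}

We verify the hypothesis using the classification of finite simple groups, which gives our main result.

\begin{thm}\label{main}
Puig's finiteness conjecture holds for every prime $p$ and every finite $p$-group, both over $\cO$ and over $k$.
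\end{thm}

A source algebra determines the Morita class of a block and the sources of its simple modules. Hence:

\begin{cor}
Donovan's conjecture holds over $\cO$ and over $k$. Moreover, only finitely many pairs of a vertex and a source occur, up to isomorphism, for the simple modules of blocks with a given defect group.
\end{cor}

We use no result of~\cite{OA1,OA2}, and we indicate where our arguments overlap with theirs. Our bounds are not explicit.

Section~2 introduces $\sigma_Q(b)$, and Section~3 proves Theorem~\ref{reduce}. Section~4 deals with groups of Lie type of bounded rank and contains the main new argument. Section~5 treats isolated blocks of classical groups of large rank. Section~6 reduces the remaining blocks to these two cases and proves Theorem~\ref{main}.

\section{Source dimensions and Puig's conjecture}

We refer to~\cite{Th,Li18} for block theory. Blocks are identified with their idempotents, and idempotents are lifted from $k$ to $\cO$ without comment. In bounding dimensions we may take $k=\overline{\FF}_p$ and enlarge $\cO$ as needed. All bounds may depend on $p$. We often use the Brauer--Feit theorem, which bounds $|\Irr(b)|$ in terms of the defect of $b$.

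Let a finite $p$-group $Q$ act on a finite group $G$, and put $\Gamma=G\rtimes Q$. For an idempotent $j\in(kG)^Q$, the module $kGj$ is a summand of $kG\cong\Ind_Q^\Gamma k$. It is indecomposable if and only if $j$ is primitive in $(kG)^Q$. For $R\le Q$, its Brauer quotient at $R$ is $kC_G(R)\Br_R(j)$, a module for
\[N_\Gamma(R)/R=C_G(R)\rtimes N_Q(R)/R.\]
By the Brou\'e correspondence, $kGj$ has a summand with vertex $R$ if and only if this Brauer quotient has a nonzero projective summand.

Call $j$ \emph{local} if it is primitive and $\Br_Q(j)\ne0$. The local idempotents correspond, up to conjugacy, to the simple $kC_G(Q)$-modules.

For a simple $k\Gamma$-module $S$ we have $\Hom_\Gamma(kGj,S)=(jS)^Q$, and the maps factoring through a projective module form $\Tr_1^Q(jS)$. Therefore
\begin{equation}\label{free}
kGj\text{ has no projective summand}\iff \Tr_1^Q(jS)=0\text{ for all simple }S.
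\end{equation}

\begin{defi}
For a $Q$-stable block $b$ of $G$, let $\sigma_Q(b)$ be the maximum of $\dim jkGj$ over the local idempotents $j\in(kGb)^Q$, or $0$ if there are none. For a block $B$ with defect group $D$, let $\sigma(B)=\sigma_D(B)$, the dimension of a source algebra of $B$.
\end{defi}

The number $\sigma_Q(b)$ depends only on the $Q$-algebra $kGb$. Its basic properties are collected below.

\begin{prop}\label{basic}
Let $Q$ act on $G$, and let $N$ be a $Q$-stable normal subgroup.
\begin{enumerate}[(i)]
\item If $j$ is primitive in $(kG)^Q$, then $\dim jkGj\le|Q|^2\sigma_R(B)$ for some $R\le Q$ and some $R$-stable block $B$ with $jB\ne0$.
\item If $Q\le G$ and $G/N$ is a $p$-group (possibly trivial), then $\sigma_Q(b)\le\sigma(B)$ for each $Q$-stable block $b$ of $N$, where $B$ covers $b$.
\item If $B$ is a block of $G$ with $\sigma_Q(B)\ne0$, then $\sigma_Q(B)\le[G:N]\,\sigma_Q(b)$ for some $Q$-stable block $b$ of $N$ covered by $B$.
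\item Suppose that irreducible characters of $G$ restrict to $N$ without multiplicity. If $b$ is a block of $N$ with $\sigma_Q(b)\neq0$, then $\sigma_Q(b)\le|\Irr(b)||\Irr(B)|\,\sigma_Q(B)$ for some $Q$-stable block $B$ covering $b$.
\item If $Z$ is a $Q$-stable central $p$-subgroup and $\bar B$ is the image of a $Q$-stable block $B$ in $k[G/Z]$, then $\sigma_Q(B)=|Z|\,\sigma_Q(\bar B)$.
\item If $Q$ permutes the factors of $G=\prod G_i$ and fixes $\bigotimes b_i$, then $\sigma_Q(\bigotimes b_i)\le\prod\sigma_{Q_i}(b_i)$, where $Q_i$ is the stabiliser of $G_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Cartan matrices are positive definite, so $\dim jkGj'$ is at most the larger of $\dim jkGj$ and $\dim j'kGj'$, for any idempotents $j,j'$.

(i) By Green's theorem, $j$ is the sum of $[Q:R]$ orthogonal conjugates of a local idempotent for some $R\le Q$.

(ii) By Green's theorem, a local idempotent of $(kN)^Q$ stays primitive in $(kG)^Q$. Every local pointed group lies in a defect pointed group.

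(iii) Let $j\in(kGB)^Q$ be local. By Krull--Schmidt, $kGj$ is a summand of $kGj'$ for some primitive $j'\in(kN)^Q$, which must be local. Now use $\dim j'kGj'=\sum_{g\in G/N}\dim j'kN({}^gj')$.

(iv) Let $j\in(kNb)^Q$ be local. By Krull--Schmidt, $kNj$ is a summand of the restriction of $kGj'$ to $N\rtimes Q$ for some local $j'\in(kG)^Q$. If $j'$ lies in $B$, then $\chi(j)\le\sum_{\psi\in\Irr(B)}\psi(j')$ for all $\chi\in\Irr(b)$. Square and sum over $\chi$.

(v) Put $\bar G=G/Z$. As $jkGj$ is free over $kZ$, it suffices to show that the image $\bar j$ of a local idempotent $j$ is local, and that non-local primitive idempotents have images killed by $\Br_Q$.

For $R\le Q$, the idempotent $\Br_R(\bar j)$ is the image of $\Br_R(j)$, which gives the second claim. The image of $C_G(R)$ is normal in $C_{\bar G}(R)$, and the quotient embeds in the $p$-group $H^1(R,Z)$. By Green's theorem $\Br_Q(\bar j)$ is therefore primitive.

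For $R<Q$, the image of $C_G(R)\rtimes N_Q(R)/R$ is subnormal in $C_{\bar G}(R)\rtimes N_Q(R)/R$, so simple modules of the latter restrict to semisimple modules of the former. Since $kGj$ has no summand with vertex $R$, criterion~\eqref{free}, applied to $\Br_R(j)$ and $\Br_R(\bar j)$, shows that $k\bar G\bar j$ has none. So $\bar j$ is local.

(vi) The group $C_G(Q)$ is a product of groups $C_{G_i}(Q_i)$, one for each orbit. Choose a local idempotent of $(kG_i)^{Q_i}$ for each orbit, and take the tensor product of all their translates. Up to conjugacy, every local idempotent of $(kG)^Q$ is a summand of such a product.
\end{proof}

\begin{lem}\label{transfer}
Let $H\le G$, and let $B$ and $c$ be blocks of $G$ and $H$ with source idempotents $i$ and $i'$. Let $f\in(\cO G)^H$ be an idempotent with $f=fBc$. If $[G:H]\chi_0(f)/\chi_0(1)$ is a unit of $\cO$ for some $\chi_0\in\Irr(B)$, then $\chi(i)\le\chi(fi')$ for all $\chi\in\Irr(B)$.
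\end{lem}

\begin{proof}
The hypothesis says that $\Tr_H^G(f)$ is a unit of $Z(\cO GB)$. Let $D'$ be the defect group belonging to $i'$, and put $A=(\cO G)^{D'}$. We have $c\in\Tr_{D'}^H\big((\cO H)^{D'}i'(\cO H)^{D'}\big)$, so $B\in\Tr_{D'}^G(Afi'A)$. By Rosenberg's lemma, $B$ is projective relative to a point of $D'$ occurring in $fi'$. That pointed group contains a defect pointed group, so a conjugate of $i$ is a summand of $fi'$.
\end{proof}

Our interest in $\sigma$ comes from the following theorem of Puig; see~\cite[\S38]{Th} and~\cite{KOW}. We recall the argument.

\begin{thm}\label{finite}
Over $\cO$ or $k$, there are only finitely many source algebras with a given defect group $P$ and a given dimension.
\end{thm}

\begin{proof}
A source algebra over $\cO$ is determined by its reduction~\cite[\S38]{Th}, so we work over $k$. A source algebra $A$ is a permutation $kP$-bimodule with $kP\cdot1$ as a summand, so we may fix this bimodule and the element $1$. The compatible associative multiplications form an affine scheme of finite type, on which the group of bimodule automorphisms fixing $1$ acts.

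Since $A$ is a summand of $A\otimes_{kP}A$ as an $A$-bimodule, the relative Hochschild cohomology $HH^2(A,kP;A)$ vanishes. The orbit map at $A$ is therefore surjective on tangent spaces, and the orbit is open. There are only finitely many open orbits.
\end{proof}

\section{Reductions for Puig's conjecture}

The defect does not bound the number of components carrying a block of defect zero. We therefore need a statement about such blocks that survives tensor products. It is due to Puig for $p'$-groups and to Salminen~\cite{Sa09} for $p\ge5$.

\begin{prop}\label{zero}
Let $b$ be a $Q$-stable block of defect zero of a finite group $N$, with $\Br_Q(b)\ne0$. Then the class of $kNb$ in the Dade group of $Q$ is torsion. In particular, $\sigma_Q(b)$ is bounded in terms of $|Q|$.
\end{prop}

\begin{proof}
The Dade group is finitely generated, and $\sigma_Q(b)$ depends only on the class, so the first assertion implies the second. Torsion is detected on sections isomorphic to $C_p\times C_p$~\cite{BT}. Deflation replaces $b$ by a block $\Br_R(b)$ of defect zero of $C_N(R)$. So assume $Q=C_p\times C_p$.

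If $p=2$, the source algebra of $k[N\rtimes Q]b$ is $kQ$ by~\cite{CEKL}, and the class is trivial.

Let $p$ be odd. By~\cite{Sa08} we may assume that $N$ is a central $p'$-extension of a simple group. By Puig's result on $p'$-groups we may then take $N$ to be the maximal $p'$-cover of a nonabelian simple group. Let $\Irr(b)=\{\chi\}$.

An element of $Q$ inducing an inner automorphism acts trivially, because $\Br_Q(b)\ne0$ and $b$ has defect zero. Classes inflated from cyclic groups are torsion, so we may assume that $Q$ embeds in $\Out(N)$. Then $N/Z(N)$ is $\mathrm{PSL}_n^\epsilon(q)$ with $p\mid(n,q-\epsilon)$, or $p=3$ and it is $\mathrm P\Omega_8^+(q)$ or $E_6^\epsilon(q)$. In each case $\Out(N)$ has metacyclic Sylow $p$-subgroups.

The case $E_6^\epsilon(q)$ does not occur. Here $Q$ would be generated by an outer inner-diagonal automorphism $\delta$ and, after conjugation, a field automorphism $F_0$ with $F_0^3=F$; see~\cite[Proposition~4.9.1]{GLS}. A lift $\tilde\delta$ to the simply connected group satisfies $F_0(\tilde\delta)=\tilde\delta z$, where $z^3=1$ and $F_0(z)=z$. So $F(\tilde\delta)=\tilde\delta$, and $\delta$ is inner, a contradiction.

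In the other cases $\chi^\alpha=\bar\chi$ for some $\alpha\in\Aut(N)$. In type $A$ this holds because transpose-inverse sends each character of $\mathrm{GL}_n^\epsilon(q)$ to its complex conjugate. In type $D_4$, triality forces $\chi$ to be trivial on $Z(N)$, and $\mathrm P\Omega_8^+(q)$ is a real group~\cite{VG}.

Now $\alpha$ normalises the stabiliser of $\chi$. A metacyclic $p$-group has at most one subgroup $C_p\times C_p$, so by the Frattini argument we may assume that $\alpha$ normalises $\Inn(N)Q$. By conjugacy of defect groups we may further assume that it normalises $Q$. Then $\alpha$ sends the class of $kNb$ to its negative. But modulo torsion the Dade group of $Q$ is generated by $\Omega(k)$, which $\alpha$ fixes. So the class is torsion.
\end{proof}

The next result uses Dade's group $G[b]$~\cite{Da}, as do the reductions in~\cite{Du,EL}.

\begin{prop}\label{clifford}
Let $N\lhd G$, and suppose that $G/N$ has a solvable normal subgroup of index at most $n$. Let $B$ be a block of $G$ with defect groups of order at most $n$. Then there are a defect group $D$ of $B$ and a $D$-stable block $b$ of $N$ covered by $B$ such that $\sigma(B)/\sigma_D(b)$ is bounded in terms of $n$.
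\end{prop}

\begin{proof}
The Fong--Reynolds correspondence preserves source algebras. So we may assume that $B$ covers a unique block of each normal subgroup containing $N$. Then $D$ covers every $p$-chief factor of $G/N$, so $|G/N|_p\le n^2$. It follows that $O_{p'}(G/N)$ has bounded index.

The group $G[b]$ consists of the $g\in G$ such that $kNbg\cong kNb$ as bimodules. We claim that it has bounded index. Let $(D_0,e)$ be a maximal $b$-Brauer pair, and put $C=C_N(D_0)$. By the Frattini argument it suffices to bound the number of bimodules $kNbg$ with $g$ centralising $D_0$ and fixing $e$. These have trivial source and vertex $\Delta D_0$, so each is determined by the head of $kCeg$ as a module for $(C\times C)\Delta N_N(D_0,e)$. That head extends the unique simple $kCe$-bimodule, and there are at most $|\Aut(D_0)|$ such extensions. This proves the claim.

Let $M$ be the intersection of $G[b]$ with the preimage of $O_{p'}(G/N)$. Each homogeneous component of $kMb$ contains a unit centralising $kNb$. These units form a central extension of the $p'$-group $M/N$ by $Z(kNb)^\times$, which is the product of $k^\times$ and a $p$-group of finite exponent. The units whose $|M/N|$th power is a scalar therefore span a $D$-stable twisted group algebra $A$ of $M/N$, and $kMb\cong kNb\otimes A$ as $D$-algebras.

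The algebra $A$ is a sum of blocks of a central $p'$-extension of $M/N$ on which $D$ acts. Now apply Proposition~\ref{basic}(iii) to $M$, followed by Propositions~\ref{basic}(vi) and~\ref{zero}.
\end{proof}

\begin{cor}\label{components}
In Proposition~\ref{clifford}, suppose that $G$ acts on a group $\prod K_i$, permuting the factors, and that $N$ is equivariantly a central quotient of this product. Put $\bar K_i=K_i/O_p(Z(K_i))$. Then $\sigma(B)$ is bounded in terms of $n$ and the numbers $\sigma_R(\bar b_i)$. Here $|R|\le n$, and $\bar b_i$ runs over the blocks of positive defect of the $\bar K_i$ that arise from blocks of $N$ covered by $B$.
\end{cor}

\begin{proof}
Central $p$-subgroups of $N$ have order at most $n$. By Propositions~\ref{clifford} and~\ref{basic}(v), it is enough to bound $\sigma_D(\bigotimes\bar b_i)$. The factors of defect zero, taken together, are covered by Proposition~\ref{zero}. There are at most $\log_pn$ other factors, so Proposition~\ref{basic}(vi) applies.
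\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduce}]
By Theorem~\ref{finite} it suffices to bound $\sigma(B)$. We use induction on the order of a defect group $D$.

We may assume that $B$ is quasiprimitive. Choose $N_0\lhd G$ maximal subject to $N_0\cap D=1$. Then $B$ covers a stable block $b_0$ of $N_0$ of defect zero. By the second Fong reduction, $kGB\cong kN_0b_0\otimes kG'B'$ as $D$-algebras. Here $G'$ is a central $p'$-extension of $G/N_0$, and $B'$ is quasiprimitive with defect group isomorphic to $D$. By Proposition~\ref{zero} we may replace $B$ by $B'$. The maximality of $N_0$ now gives that every normal subgroup meeting $D$ trivially is central.

Suppose that $R=O_p(G)\ne1$. Then $C=C_G(R)$ has bounded index in $G$. By Proposition~\ref{basic}(iii), (v) and (ii), $\sigma(B)$ is bounded in terms of $\sigma$ for a block of $CD/R$ with defect groups of order at most $|D/R|$. Induction applies.

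Otherwise $F^*(G)=Z(G)K_1\cdots K_t$, where $Z(G)$ is a $p'$-group and the $K_i$ are the components. Each $K_i$ carries a block of positive defect, so $p^t\le|D|$. By Schreier's conjecture, $G/F^*(G)$ has a solvable normal subgroup of index at most $t!$. Corollary~\ref{components} and the hypothesis complete the proof.
\end{proof}

\section{Groups of Lie type of bounded rank}

From now on $\bG$ is a connected reductive group over $\overline{\FF}_r$, with $r\ne p$, and $F$ is a Steinberg endomorphism. We write $G=\bG^F$, and similarly for other groups. For a parabolic subgroup $\bP=\bM\bU$ with $F$-stable Levi complement $\bM$, put
\[Y_\bU=\{g\bU: g^{-1}F(g)\in\bU F(\bU)\},\qquad X_\bP=Y_\bU/M.\]
A homomorphism $\theta:M\to k^\times$ defines a rank one local system $\cL_\theta$ on $X_\bP$.

For a sequence $\bv$ of simple reflections of the Weyl group $W$, with product $v$, we have the usual $\bT^{vF}$-torsor $Y(\bv)\to X(\bv)$. Elements of $W$ are identified with reduced words. Put
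\[R_w=\RG(Y(w),k),\qquad R_{\bv,\theta}=\RG(X(\bv),\cL_\theta).\]
We use the following results.

\begin{enumerate}[(D1)]
\item The $R_w$ generate the category of perfect complexes. If $S$ is simple and $w$ is minimal with $\Hom^*(R_w,S)\ne0$, then the projective cover $P_S$ occurs in the minimal complex of $R_w$ only in degree $\ell(w)$. See~\cite[Theorem~A and \S8]{BR03} and~\cite{Dud}.

\item The smooth compactification $\iota:X(\bv)\to\overline X(\bv)$ is stratified by the $X(\bv')$, with $\bv'$ a subword of $\bv$. On each stratum, $R^i\iota_*\cL_\theta$ is a sum of at most $2^{\ell(\bv)}$ copies of some $\cL_{\theta'}$~\cite[Th\'eor\`eme~7.7]{BR03}.

\item If $w$ has minimal length in its $F$-conjugacy class, then $X(w)$ is affine~\cite{BR08}.

\item If a finite group acts on a quasi-projective variety $Z$, then $\RG(Z,k)$ has a canonical representative in the homotopy category of $p$-permutation modules. It lies in degrees $0,\dots,2\dim Z$, and its terms are summands of sums of permutation modules on orbits in $Z$. Its Brauer quotient at a $p$-subgroup $R$ is the representative of $\RG(Z^R,k)$~\cite{Ri}.

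\item Here $\bG$ may be disconnected. A $p$-subgroup of $G\times M^{\rm op}$ with a fixed point on $Y_\bU$ is conjugate under $G$ to a diagonal subgroup $\Delta R$ with $R\le M$. Moreover $Y_\bU^{\Delta R}$ is the variety $Y_{C_\bU(R)}$ of $C_\bG(R)$~\cite[Proposition~3.4, Lemma~3.7]{BDR}.
\end{enumerate}

We also use two standard facts about a $p$-group $R$, which follow by induction from the cyclic case~\cite{DM}. If $R$ acts algebraically on $\bG$, then $C_\bG(R)$ is reductive, and its component group is a $p$-group of order bounded in terms of $|R|$ and $\dim\bG$. If $\bH$ is reductive, the number of conjugacy classes of homomorphisms $R\to\bH^F$ is bounded in terms of $|R|$, $\dim\bH$ and $|\bH/\bH^\circ|$.

The Cartan bound in the next result is also proved in~\cite{OA1}, using the tilting modules of Eteve~\cite{Et} and Zhu~\cite{Zh}. We need the statement about cohomology as well, and give a direct proof of both.

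\begin{prop}\label{mult}
Let $b$ be a block of $G$. The composition length of $bH_c^*(X_\bP,\cL_\theta)$, for all $\bP$ and $\theta$, and the Cartan invariants of $b$ are bounded in terms of $\dim\bG$ and the defect of $b$.
\end{prop}

\begin{proof}
\emph{Step 1: $\dim H^*(R_w\otimes^L_{kG}R_{\bv,\theta})$ is bounded for $\bv$ of bounded length.}

Let $\bB=\bT\bU$ be an $F$-stable Borel subgroup with $\bT$ stable under $F$. For $\bv=(s_1,\dots,s_n)$ put
\[\bA=\bU\dot s_1\bU\times^\bU\cdots\times^\bU\bU\dot s_n\bU,\]
with $\bA=\bU$ if $n=0$, and let $\pi:\bA\to\bG$ be the product map. The variety $\{(g,x)\in\bG\times\bA:g^{-1}F(g)=\pi(x)\}$ is a $\bU$-torsor over $Y(\bv)$, and similarly for $w$. Up to shift, we must therefore bound the cohomology of $Z/\bT^{vF}$ with coefficients in $\cL_\theta$, where
\[Z=\{(g,x)\in\bG\times\bA:\ g\pi(x)F(g)^{-1}\in\bU\dot w\bU\}.\]

Stratify $Z$ by the Bruhat decomposition $g=u\dot ytu'$, and substitute $x'=tu'xF(u')^{-1}\dot v^{-1}t^{-1}\dot v$. The condition becomes
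\[\dot y\,\pi(x')\lambda(t)F(\dot y)^{-1}\in\bU\dot w\bU,\qquad\text{where }\lambda(t)=\dot v^{-1}t\dot vF(t)^{-1}.\]
The group $\bT^{vF}=\ker\lambda$ fixes $x'$ and translates $t$. So the quotient of the stratum is an affine space bundle over
\[V_y=\{x'\in\bA:\dot y\pi(x')F(\dot y)^{-1}\in\bB w\bB\},\]
and the local system is pulled back from a Kummer system along a morphism $V_y\to\bT$.

Apart from an affine space factor, $V_y$ is defined by prescribing the Bruhat cell of a product $\dot y\,x_1(a_1)\dot s'_1\cdots x_m(a_m)\dot s'_m$. Here the $s'_i$ are simple reflections with root subgroups $x_i$, and $m=n+\ell(y)$. Prescribe also the cells of all partial products, as in Deodhar's decomposition~\cite{De}. Each $a_i$ is then free, or equal to a regular function of the earlier coordinates, or different from such a function. This gives at most $2^m$ pieces of the form $\mathbb A^a\times\mathbb G_m^c$, with $c\le m$. A morphism from such a piece to $\bT$ is monomial, so each piece contributes at most $2^c$.

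\emph{Step 2: a seminorm.} For $X\in D^b(kG)$ perfect, put
\[\|X\|=\max_{v\in W,\,\theta}\dim\Hom^*(X,R_{v,\theta}).\]
This is subadditive on triangles and does not increase on passing to summands. The space $\Hom^*(R_w,R_{v,\theta})$ is dual to $H^*(R_w\otimes^L_{kG}R_{v,\theta}^*)$. By Poincar\'e duality and (D2), the dual complex $R_{v,\theta}^*$ is an iterated extension of boundedly many shifts of complexes $R_{\bv',\theta'}$. So $\|R_w\|$ is bounded, by Step~1.

Let $S$ be a simple module. Its \emph{level} is the least length of an element $w$ with $\Hom^*(R_w,S)\ne0$. For such $w$, the Euler characteristic of $\Hom^*(R_w,S)$ is nonzero by (D1). It depends only on the $F$-class of $w$, so $w$ has minimal length in its class. By (D3), the minimal complex of $R_w$ lies in degrees $\ell(w),\dots,2\ell(w)$. Its lowest term is the injective hull of $H_c^{\ell(w)}(Y(w),k)$, and contains $P_S$.

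Taking a $\bT^{wF}$-eigenvector in $\Hom_G(S,H_c^{\ell(w)}(Y(w),k))$, we see that $S$ embeds in the lowest cohomology group of some $R_{w,\theta}$. It follows that
\begin{equation}\label{top}
\dim\Hom_G(H^{\rm top}(X),S)\le\|X\|\quad\text{for all perfect $X$ and all simple $S$.}
\end{equation}

\emph{Step 3: $\|P_S\|$ is bounded for $S$ in $b$.} Use induction on the level, with $w$ as in Step~2. By (D1), the terms of the minimal complex of $bR_w$ in degrees above $\ell(w)$ involve only projective covers of simple modules of smaller level. By~\eqref{top}, the top term has boundedly many indecomposable summands, so it has bounded norm. Deleting it leaves a minimal complex of bounded norm. After at most $\ell(w)$ such deletions only the term in degree $\ell(w)$ remains, and $P_S$ is a summand of it.

Thus $S$ has bounded multiplicity in every $H^*(R_{v,\theta})$. Each ordinary irreducible character occurs in the cohomology of a characteristic zero lift of some $R_{v,\theta}$. So the decomposition numbers of $b$, and hence its Cartan invariants, are bounded.

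\emph{Step 4: general $\bP$.} The preimage of $X_\bP$ in the flag variety is $Y_\bU\times_M\mathcal B$, where $\mathcal B$ is the flag variety of $\bM$. Stratifying $\mathcal B$ by Deligne--Lusztig varieties and using transitivity, we see that its cohomology with coefficients in $\cL_\theta$ is built from at most $|W|$ complexes $R_{v,\theta'}$. So the spectral sequence with
\[E_2^{a,c}=bH_c^a(X_\bP,\cL_\theta)\otimes H^c(\mathcal B,k)\]
has an abutment of bounded length. The term $E^{a,0}_2$ can only receive differentials, and only from columns $a'<a$. Induction on $a$ finishes the proof.
\end{proof}

By~\cite[Theorem~1.2]{BDR}, the complexes attached to tori generate $D^b(kG)$ only when all elementary abelian $p$-subgroups are toral. The next criterion lets us treat the general case by admitting Levi subgroups. Its proof rests on the support theory of Benson, Iyengar and Krause~\cite{BIK}.

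\begin{lem}\label{generate}
Let $\Gamma$ be a finite group and $\mathcal X$ a set of objects of $D^b(k\Gamma)$. Suppose that the following hold for each elementary abelian $p$-subgroup $E$, including $E=1$, where $C=C_\Gamma(E)$.
\begin{enumerate}[(a)]
\item For each $X\in\mathcal X$ there is a morphism $X|_C\to X(E)$ in $D^b(kC)$ whose cone lies in the thick subcategory generated by the modules induced from subgroups not containing $E$.
\item The module $k[C/E]$ lies in the thick subcategory generated by the $X(E)$.
\end{enumerate}
Then $\mathcal X$ generates $D^b(k\Gamma)$ as a thick subcategory.
\end{lem}

\begin{proof}
Work in $K(\mathrm{Inj}\,k\Gamma)$, whose compact objects form $D^b(k\Gamma)$. If the conclusion fails, there is $Y\ne0$ with $\Hom^*(X,Y)=0$ for all $X\in\mathcal X$. Applying a local cohomology functor, we may assume that the support of $Y$ is a single homogeneous prime $\fp$ of $H^*(\Gamma,k)$.

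By Quillen's stratification, $\fp$ comes from a prime $\fr$ of $H^*(E,k)$ with $E$ minimal, and the pair $(E,\fr)$ is unique up to conjugacy. Let $\fq$ be the corresponding prime of $H^*(C,k)$. The restriction $Y|_C$ is a direct sum of components indexed by the primes over $\fp$. Let $Y'$ be the component at $\fq$. By the subgroup theorem~\cite[\S11]{BIK}, $Y'|_E\ne0$, while $Y'$ restricts to zero on subgroups of $C$ not containing $E$.

We claim that $\Hom_C^*(X,Y')=0$ for $X\in\mathcal X$. Let $m$ be a homogeneous element of this group, and let $a\in H^*(C,k)$, of even degree if $p$ is odd. The transfer of $am$ to $\Gamma$ is zero. Restrict it back to $C$ and take the $\fq$-component.

In the Mackey formula, an element $g$ contributes only if some prime for $C\cap{}^gC$ lies over both $\fq$ and ${}^g\fq$. Since $E$ is central in $C$, Quillen's theorem then forces $g$ to lie in the stabiliser $N$ of $(E,\fr)$. Hence
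\[\sum_{g\in N/C}{}^ga\cdot{}^gm=0\quad\text{for all }a.\]
The group $N/C$ acts freely on the open stratum of $E$, which injects into the variety of $C$. So it acts faithfully on $H^*(C,k)/\fq$. By Dedekind's lemma there are homogeneous elements $a_i$ with $\det({}^ga_i)\notin\fq$. As $\Hom_C^*(X,Y')$ is $\fq$-local, $m=0$, proving the claim.

Now (a) gives $\Hom_C^*(X(E),Y')=0$, and (b) gives $\Hom_E^*(k,Y')=0$. Since $E$ is a $p$-group, $Y'|_E=0$, a contradiction.
\end{proof}

\begin{lem}\label{tate}
Let $Y$ be a complex of finitely generated permutation $kQ$-modules in degrees $0,\dots,n$. Suppose that its Brauer quotients satisfy $\dim H^*(Y(R))\le n$ for all $1\ne R\le Q$. Then $\dim\hat H^m(Q,Y)$ is bounded in terms of $|Q|$, $n$ and $m$.
\end{lem}

\begin{proof}
Assume that $Y$ has no contractible summand. It suffices to bound the number of summands $k[Q/R]$ of each $Y^i$, for $R\ne1$. We use downward induction on $R$, and then on $i$.

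Write $Y^i(R)=F^i\oplus N^i$, where the free $k[N_Q(R)/R]$-module $F^i$ comes from these summands. The module $N^i$ comes from larger stabilisers, so it has bounded dimension. By minimality, the component $F^{i-1}\to F^i$ of the differential has image in the radical. Hence the rank of $F^i$ is at most $\dim H^i(Y(R))+\dim Y^{i+1}(R)+\dim N^{i-1}$.
\end{proof}

\begin{thm}\label{bounded}
Let $Q$ act on $\bG$ by algebraic automorphisms commuting with $F$. Let $b$ be a $Q$-stable block of $G$ with coefficients in a finite field $\FF$. Then $\sigma_Q(b)$ is bounded in terms of $|Q|$, $\dim\bG$, $|\FF|$ and the defect of $b$.
\end{thm}

\begin{proof}
We use induction on $|Q|$. The case $Q=1$ is Proposition~\ref{mult}. Let $Q\neq1$, put $\hat\bG=\bG\rtimes Q$ and $\Gamma=\hat\bG^F$, and let $j\in(kGb)^Q$ be local. The Cartan invariants are bounded, so it suffices to bound $\dim jS$ for each simple $k\Gamma b$-module $S$. By~\eqref{free},
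\begin{equation}\label{size}
\dim jS\le|Q|\dim(jS)^Q=|Q|\dim\hat H^0(Q,jS).
\end{equation}

\emph{Step 1: for $1\ne R\le Q$, the number $m_R$ of primitive summands of $\Br_R(j)$ in $kC_G(R)$ is bounded.}

The blocks of $C_G(R)$ occurring in $\Br_R(b)$, and the blocks of $C_\bG^\circ(R)^F$ that they cover, are bounded in number and in defect. Galois conjugation over $\FF$ permutes them, so they are defined over a field of bounded order. Thus the inductive hypothesis applies to them for the action of subgroups of $N_Q(R)/R$.

We have $m_Q=1$. For $R<Q$, decompose $\Br_R(j)$ into primitive idempotents of $(kC_G(R))^{N_Q(R)/R}$. Each has boundedly many primitive summands in $kC_G(R)$, by induction and Proposition~\ref{basic}(i),(iii). None has trivial defect group, because $kGj$ has no summand with vertex $R$. At most $m_{R'}$ of them have defect group $R'/R\ne1$. Downward induction on $R$ completes this step.

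\emph{Step 2: generators.} Let $E\le\Gamma$ be an elementary abelian $p$-subgroup. Let $\bS$ be an $F$-stable maximal torus of $C_\bG^\circ(E)$, and put $\bM=C_\bG(\bS)$. A generic cocharacter of $\bS$ defines an $E$-stable parabolic subgroup $\bM\bU$. Every Borel subgroup of $C^\circ_\bG(E)$ containing $\bS$ arises as $\bS C_\bU(E)$ in this way.

We have $C_\bM^\circ(E)=\bS$. So $C_{[\bM,\bM]}(E)$ is finite, hence a $p$-group, and the same holds for $\bS\cap[\bM,\bM]$. Therefore each $\theta:\bS^F\to k^\times$ extends to an $E$-invariant homomorphism on $M/[\bM,\bM]^F$, and then to $ME$. Let $\mathcal X$ consist of all the complexes
\[X=\RG(Y_\bU^{\hat\bG},k)\otimes^L_{k[ME]}\theta=\RG(Y_\bU^{\hat\bG}/ME,\cL_\theta).\]
By (D4), these are complexes of $p$-permutation $k\Gamma$-modules in a bounded range of degrees. Their Brauer quotients $X(R)$ compute the cohomology of the fixed point varieties.

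We check the hypotheses of Lemma~\ref{generate}. Restriction to the fixed points and (D4) give (a).

For (b), take $X$ constructed from $E$. Let $Y'$ be the variety $Y_{C_\bU(E)}$ of $C_{\hat\bG}(E)$, and put $N=C_{ME}(E)$ and $C=C_\Gamma(E)$. By (D5), $X(E)$ has the summand $\RG(Y',k)\otimes^L_{kN}\theta$. The group $N$ is the product of $O_{p'}(\bS^F)$ and a $p$-group, so every simple $kN$-module is one of our characters $\theta$. Hence the thick subcategory in (b) contains
\[\RG(Y',k)\otimes^L_{kN}k[N/E]\cong k[C/E]\otimes^L_{kC}\RG(Y',k).\]
By (D1), the complexes $\RG(Y',k)$ generate the perfect complexes for $kC$ as $\bS$ and $\bU$ vary. This gives (b). So the $bX$ generate $D^b(k\Gamma b)$.

\emph{Step 3: the generators are bounded.} Let $R\le Q$. The $R$-fixed points on $Y^{\hat\bG}_\bU/ME$ split according to conjugacy classes of homomorphisms $R\to ME$. By (D5), they form a disjoint union of boundedly many varieties $X_{\bP'}$ for $C_\bG^\circ(R)$, and $\cL_\theta$ restricts to local systems of the same kind. By Proposition~\ref{mult}, $\Br_R(b)H^*(X(R))$ has bounded length.

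For $R\ne1$, Step~1 now bounds the dimension of the cohomology of $(jX)(R)=\Br_R(j)X(R)$. By Lemma~\ref{tate}, $\dim\hat H^m(Q,jX)$ is bounded for $m$ in any bounded range.

\emph{Step 4: uniform generation.} Discard the $X$ for which $bX$ is acyclic. For the others, the restriction of $\theta$ to a maximal torus of $\bM$ lies in the geometric conjugacy class attached to $b$~\cite[\S11]{BR03}. This class is stable under $\theta\mapsto\theta^{|\FF|}$, and contains at most $|W|$ characters of the torus. So $\theta$ has bounded order. After a bounded extension of $\FF$, all the remaining $bX$ and all simple modules of $k\Gamma b$ are defined over $\FF$.

The basic algebra $\Lambda$ of $\FF\Gamma b$ has bounded dimension, so there are finitely many possibilities for it. The $bX$ give objects of $D^b(\Lambda)$ whose cohomology has bounded length and lies in bounded degrees. There are finitely many such objects, since $\FF$ is finite. So there are only finitely many possibilities for $\Lambda$ together with this set of objects.

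In each case that occurs, the set generates $D^b(\Lambda)$, because generation descends along finite field extensions by restriction of scalars. Consequently each simple module $S$ is obtained from bounded shifts of the $bX$ by taking boundedly many cones and summands. Step~3 now bounds $\dim\hat H^0(Q,jS)$, and~\eqref{size} finishes the proof.
\end{proof}

To allow field automorphisms we use restriction of scalars, an idea of Digne also used in~\cite{Ru}. Let $\bK$ be simple and simply connected, with $K=\bK^F$ quasisimple, and let $Q\le\Aut(K)$. Then $Q$ lies in $\bK_{\rm ad}^F\rtimes A$, where $A$, the image of $Q$, is a $p$-group of graph and field automorphisms.

Write $A=\tilde A/\langle F\rangle$, with $\tilde A$ generated by standard bijective endomorphisms of $\bK$. Then $\tilde A=A_0\rtimes\langle F_0\rangle$, where $A_0$ consists of algebraic automorphisms and $F_0$ is a Steinberg endomorphism. The group of $A_0$-equivariant maps $h:A\to\bK$ is isomorphic to $\bK^m$, where $m=[A:A_0]\le|Q|$. Give it the Steinberg endomorphism
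\[(F'h)(a)=F_0\big(h(F_0^{-1}a)\big).\]
Evaluation at $1$ identifies its group of fixed points with $K$, and right translation realises the action of $A$. Thus \emph{$Q$ acts on $\bK^m$ by algebraic automorphisms commuting with $F'$.}

For a semisimple $p'$-element $s$ of the dual group, let $e_s$ be the central idempotent of Brou\'e and Michel attached to $s$.

\begin{cor}\label{boundedcor}
Let $b$ be a $Q$-stable block of $K=\bK^F$ occurring in $e_s$, where $s^{60}=1$. Then $\sigma_Q(b)$ is bounded in terms of $|Q|$, the rank of $\bK$ and the defect of $b$.
\end{cor}

\begin{proof}
We may ignore the finitely many $K$ that are not quasisimple. The idempotent $e_s$ is defined over a field of bounded order. Each of its blocks meets $\cE(K,s)$~\cite[Theorem~9.12]{CE04}, a set of bounded size. So $b$ is defined over a field of bounded order, and Theorem~\ref{bounded} applies to $\bK^m$.
\end{proof}

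\section{Classical groups}

The runner moves used here go back to Scopes~\cite{Sc} and Hiss--Kessar~\cite{HK}, and related moves are used in~\cite{OA1}. We realise them by Gelfand--Graev characters, in the spirit of the divided powers of~\cite{CR}.

\begin{prop}\label{classical}
Let $p$ be odd, and let $\bK$ be simple and simply connected of classical type and rank greater than $4$. If $K=\mathrm{SL}_n^\epsilon(q)$, assume that $p\nmid q-\epsilon$. Let $b$ be a $Q$-stable block of $K$ occurring in $e_s$, with $s$ isolated. Then $\sigma_Q(b)$ is bounded in terms of $|Q|$ and the defect of $b$.
\end{prop}

\begin{proof}
\emph{Step 1: the quantity to be bounded.} Since $p$ is odd, $Q$ acts through $\bK^F_{\rm ad}\rtimes A$. Here $A$ is generated by a standard Frobenius map $F_0$ with $F=F_0^{|A|}$. Take a regular embedding $\bK\le\bG$ compatible with $F_0$. As $p\nmid|Z(K)|$, the group $Z=O_p(Z(G))$ is a direct factor of $G$, and $K$ has $p'$-index in $G/Z$. We factor out $Z$ throughout.

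Restriction from $G$ to $K$ is multiplicity free~\cite[Theorem~15.11]{CE04}, and $Q$ lifts to a $p$-subgroup of $\hat G=(G/Z)\rtimes A$. By Proposition~\ref{basic}(iv),(ii), it suffices to bound $\sigma(\hat b)$. Here $b$ now denotes an $A$-stable block of $G$ in an isolated series $e_s$, and $\hat b$ is the block of $\hat G$ covering it. We may take $s$ to be fixed by $F_0$.

By Green's theorem, $\hat b$ has a source idempotent $i\in\cO[G/Z]$. Put
\[\mu(b)=\max\{\chi(i):\chi\in\Irr(b)\cap\cE(G,s)\}.\]
It suffices to bound $\mu(b)$. Indeed, $\cE(G,s)$ is a basic set~\cite[Theorem~14.4]{CE04}, so a virtual projective character of $b$ is determined by its coordinates there. The orthogonal projection of $\mathbb Q\Irr(b)$ onto the span of the projective characters has entries of absolute value at most $1$, with denominators dividing the order of a defect group. So there are finitely many possibilities for this span, and the remaining coordinates are bounded as well. (Compare~\cite[\S2]{OA1}.) This bounds $\dim ik[G/Z]i$, and hence $\sigma(\hat b)$.

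\emph{Step 2: labels.} The group $C=C_{\bG^*}(s)^F$ has one or two classical factors over $\FF_{q^a}$. Here $a=1$, except that $a=2$ when $F$ interchanges two algebraic factors. Put $q_1=q^2$ for unitary groups and $q_1=q^a$ otherwise.

Jordan decomposition labels $\cE(G,s)$ by a partition or a symbol for each factor. It is determined by the multiplicities in Deligne--Lusztig characters, and commutes with Harish-Chandra induction~\cite[\S\S4.6--4.7]{GM}. As $|A|$ is odd, $A$ fixes every character in $\cE(G,s)$, so each extends to $G\rtimes A$.

Regard a label as a set $\Lambda$ of beads, containing all sufficiently negative positions and taken up to translation.
\begin{itemize}
\item For linear and unitary groups the positions are $\ZZ$, and $\tau$ is translation by $1$ and $2$ respectively.
\item For symbols the positions are $\ZZ/2\times\ZZ$. Here $\tau$ is translation by $(0,1)$, and $t$ is translation by $(1,0)$. The sets $\Lambda$ and $t\Lambda$ give the same character. If $\Lambda=t\Lambda$, then $\Lambda$ is \emph{degenerate} and stands for a sum of two characters of equal degree.
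\end{itemize}
Harish-Chandra restriction follows the branching rules of the relative Weyl groups. In particular, restrict to a Levi subgroup with an extra factor $\mathrm{GL}_m(q_1)$, and take the part on which that factor acts by its Steinberg character. The result is the sum of the labels obtained by moving $m$ distinct beads once each by $\tau^{-1}$, that is, by removing a vertical strip.

Define a translation $\rho$ as follows.
\begin{itemize}
\item For unitary groups with $-q$ of odd order $d$ modulo $p$, let $\rho$ be translation by $d$.
\item For symbols with $q_1$ of even order $2e$ modulo $p$, let $\rho=t\tau^e$.
\item Otherwise let $\rho=\tau^e$, where $e$ is the order of $q_1$ modulo $p$.
\end{itemize}
We call $p$ \emph{unitary} in the first two cases and \emph{linear} in the third. The case is the same for all factors of $C$.

The $\rho$-orbits are the \emph{runners}. Moving beads down their runners as far as possible gives the \emph{core} $\kappa$, and the number of moves is the \emph{weight} $w$. The blocks meeting $\cE(G,s)$ are classified by the cores, except that a degenerate core of weight zero gives two blocks. The defect depends only on the weights, and bounds them~\cite{FS82,FS89,CE99}. By the hook formula, the defect of a character depends only on the distances between beads and lower gaps on the same runner.

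\emph{Step 3: linear primes.} Choose a standard Levi subgroup $\bL$, with unipotent radical $\bU$, such that $C_{\bL^*}(s)$ replaces each factor of weight $w$ by $\mathrm{GL}_{ew}(q_1)$ times a factor of the rank of its core.

Each core consists of at most two partitions, one on each $\tau$-orbit. Add $ew$ boxes to the first row of one of largest size. This gives a character $\chi_0\in\Irr(b)$. Its Harish-Chandra restriction contains a character $\psi_0$ labelled by the trivial characters of the $\mathrm{GL}_{ew}(q_1)$ and by the cores. Let $c$ be the block of $\psi_0$.

The added boxes form a single row. By our choice of partition, the label of $\chi_0$ contains $t\kappa$ in the relevant way only if $t\kappa=\kappa$. So $\psi_0$ is the only constituent in $c$, and it occurs once. By the hook formula, $\chi_0$ and $\psi_0$ have the same defect.

Thus Lemma~\ref{transfer} applies to $\hat L=(L/Z)\rtimes A\le\hat G$, with $f=be_Uc$ and $e_U=|U|^{-1}\sum_{u\in U}u$. The branching multiplicities are bounded, since each $ew$ is bounded. Hence $\mu(b)$ is bounded in terms of $\sigma(\hat c)$.

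The factors of $[\bL,\bL]^F$ either carry blocks of defect zero, or have bounded rank and carry blocks in series of elements of order at most $2$. So Corollaries~\ref{components} and~\ref{boundedcor} bound $\sigma(\hat c)$.

\emph{Step 4: runner moves for unitary primes.} Fix a factor of $C$. Now $\tau$ permutes the runners cyclically. Number them modulo $N$ so that $\tau$ adds $1$. For symbols, $N=2e$ and $t$ adds $e$.

A \emph{move across $h$} takes a bead from runner $h+1$ to runner $h$ by $\tau^{-1}$. Let $k_h$ be the number of beads of $\Lambda$ that can be moved across $h$ into a gap, minus the number that can be moved the opposite way. This depends only on $\kappa$, and $\sum_h k_h=-2$. The $k_h$ determine $\kappa$. So if they are all at most $5w+4$, the factor has bounded rank.

Inspection of two adjacent runners gives the following.
\begin{itemize}
\item At most $\max(k_h,0)+w$ beads can be moved across $h$, and none can if $k_h\le-w$.
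\item If $k_h\ge w$, then exactly $k_h$ beads can be moved. Moving them all interchanges the two runners, and preserves the weight and the distances in the hook formula.
\end{itemize}

Suppose that $k_i>5w+4$. If we have symbols, $e\ge2$ and $k_{i+e}\ge w$, make all possible moves across both $i$ and $i+e$. Otherwise make all possible moves across $i$ only. Let $g_h$ be the number of moves made across $h$, and put $m=\sum g_h$. Let $\Lambda'$ be the result, with core $\kappa'$. The numbers $g_h$ and the core $\kappa'$ depend only on $\kappa$ and $w$.

\emph{Claim: $\Lambda'$ is the only set with core $\kappa'$ or $t\kappa'$ obtained from $\Lambda$ by removing a vertical strip of size $m$.}

Let $\Lambda''$ be such a set, obtained by $f_h$ moves across $h$. It suffices to show that $f_h=g_h$ for all $h$, since the moves are then forced. If the core is $\kappa'$, counting beads on runners shows that $f_h-g_h$ is constant, hence zero. If the core is $t\kappa'$, the same count gives
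\[f_h+f_{h+e}=g_h+g_{h+e}\quad\text{for all }h.\]

Let $e\ge2$. Then all moves are across $i$ or $i+e$, and these involve disjoint pairs of runners. If we moved across both, then $f_i\le g_i$ and $f_{i+e}\le g_{i+e}$, so equality holds.

If we moved across $i$ only, suppose that $f_{i+e}>0$. Then $|k_{i+e}|<w$ and $f_{i+e}\le2w$. Computing $k_i(\Lambda'')$ in two ways gives $2f_{i+e}-k_i=k_{i+e}$. So $k_i<5w$, a contradiction.

Let $e=1$. Computing $k_i(\Lambda'')$ in two ways gives $f_{i+1}=(k_i-1)/2$. No bead of $\Lambda$ can be moved across $i+1$ into a gap. So a bead of the strip that moves across $i+1$ lies above a gap on its own runner. At most $w$ beads do so. Hence $k_i\le2w+1$, a contradiction. The claim follows.

\emph{Step 5: realising the moves.} Choose a standard Levi subgroup $\bL$ for which $C_{\bL^*}(s)$ has an extra factor $\mathrm{GL}_m(q_1)$ taken from our factor. Write $\bL=\bJ\bH$. Here $\bJ$ and $\bH$ are generated by $Z(\bL)$ together with, respectively, the new type $A$ part and the remaining part of $[\bL,\bL]$.

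Both groups have connected centre $Z(\bL)$, so $L=JH$. The index $[Z(\bL)^F:Z(\bG)^F]$ is $q-1$ or $q^2-1$, and is prime to $p$ because $p$ is unitary. So $\bH$ is a group of the same kind as $\bG$, with the same $Z$.

Let $V$ be the product of $U$ and the standard maximal unipotent subgroup of $J$. Let $e_\psi\in\cO V$ be the idempotent of an $A$-stable regular character of the latter subgroup, extended trivially over $U$. It commutes with $H$ and with $A$. Let $c$ be a block of $H$ with the new cores, chosen so that $f=be_\psi c\neq0$.

Applying $f$ to $\chi\in\Irr(b)\cap\cE(G,s)$ amounts to Harish-Chandra restriction, followed by taking the Gelfand--Graev multiplicity space for $J$ and projecting to $c$. The eigenvalues on the natural module of the dual group show that only the series of $s$ in $L$ contributes. In that series, the regular character of $J$ is the one with the Steinberg label. So, by the claim, $f$ sends the label $\Lambda$ to the part of $\Lambda'$ lying in $c$.

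The result is irreducible or zero, unless $\kappa$ is nondegenerate and $\kappa'$ is degenerate, when it has at most two constituents. (If $\Lambda$ is degenerate, so is $\Lambda'$, and by symmetry each of its two characters goes to one character.) All constituents have the same defect as $\chi$. As $p$ is odd, Lemma~\ref{transfer} applies to $(H/Z)\rtimes A\le\hat G$. It gives $\mu(b)\le\mu(c)$, or $\mu(b)\le2\mu(c)$ in the exceptional case.

A degenerate core has $k_{i+e}=k_i$, so it is moved across both $i$ and $i+e$ and remains degenerate. Thus the exceptional case occurs at most once for each factor. Repeating the construction, we reach a block $c$ with the same weights, in a group of bounded semisimple rank, such that $\mu(b)\le4\mu(c)$. Corollaries~\ref{components} and~\ref{boundedcor} bound $\sigma(\hat c)$, and hence $\mu(c)$.
\end{proof}

\section{Puig's conjecture}

It remains to pass to isolated series in the presence of $Q$. Let $Q$ act algebraically on $\bG$, commuting with $F$. Let $R\le Q$, let $\bS$ be an $F$-stable maximal torus of $C_\bG^\circ(R)$, and let $\theta$ be a $p'$-character of $\bS^F$.

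Taking successive centralisers along a chief series of $R$ gives an $R$-stable and $F$-stable maximal torus $\bS^+\ge\bS$ of $\bG$. Let $\theta^+$ be the unique $R$-invariant $p'$-extension of $\theta$ to $(\bS^+)^F$. We use the following results, the last two applied to $\bG\rtimes Q$.

\begin{enumerate}[(J1)]
\item If $C_{\bG^*}(s)\le\bL^*$, then $H_c^*(Y_\bU,k)e_s^L$ is concentrated in degree $\dim Y_\bU$, and induces a Morita equivalence between $kLe_s^L$ and $kGe_s^G$~\cite[\S11]{BR03}.

\item The idempotent $\Br_R(e_s)$ is the sum of the idempotents of those series of $C_\bG^\circ(R)$ whose pairs $(\bS,\theta)$ have $(\bS^+,\theta^+)$ in the series of $s$~\cite[Theorem~4.14]{BDR}.

\item In (J1), if $R$ stabilises $\bL$, $\bU$ and $e_s^L$, then $H_c^*(Y_\bU^R,k)\Br_R(e_s^L)$ is concentrated in degree $\dim Y_\bU^R$. This follows from (J2), \cite[Proposition~4.11]{BDR} and~\cite[\S11]{BR03}; see also~\cite[\S2]{Ru}.
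\end{enumerate}

For a pair $(\bT,\theta)$, regard $\theta$ as a character of the cocharacter lattice of $\bT$. Let $\bL_\theta$ be the smallest Levi subgroup containing $\bT$ and all roots whose coroots lie in $\ker\theta$.

The use of representation spheres below is suggested by the work of Bouc and Yal\c c\i n~\cite{BY}.

\begin{prop}\label{jordan}
Suppose that $Z(\bG)/Z^\circ(\bG)$ is a $p$-group, and let $b$ be a block of $G$ with $\sigma_Q(b)\ne0$. Then there are a $Q$-stable pair $(\bT,\theta)$, with $\theta$ of $p'$-order, and a $Q$-stable block $c$ of $L=\bL^F$, where
\[\bL=C_\bG\big((Z^\circ(\bL_\theta)^Q)^\circ\big),\]
with the following properties. The block $c$ lies in the series of $(\bT,\theta)$ and has the same defect as $b$, and $\sigma_Q(b)/\sigma_Q(c)$ is bounded in terms of $|Q|$.
\end{prop}

\begin{proof}
Choose a local idempotent $j$ realising $\sigma_Q(b)$, and let $S$ be the corresponding simple $kC_G(Q)$-module. Let $S_0$ be a simple constituent of its restriction to $C_\bG^\circ(Q)^F$.

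By (D1), there is a pair $(\bS,\theta_0)$ for $C_\bG^\circ(Q)$ such that the Deligne--Lusztig induction of the projective cover of $\theta_0$ has nonzero Euler pairing with $S_0$. Put $(\bT,\theta)=(\bS^+,\theta_0^+)$, and let $s$ be dual to this pair. The hypothesis on the centre makes $C_{\bG^*}(s)$ connected, so it lies in $\bL^*$.

The torus defining $\bL$ is centralised by $Q$. So a generic cocharacter of it gives a $Q$-stable parabolic subgroup $\bL\bU$. Let $X$ be the complex (D4) for $Y_\bU$, cut by $e_s^L$. It carries an action of $(G\times L^{\rm op})\rtimes Q$. By (J2) and transitivity of induction, $\Hom^*(X(Q),S)\ne0$. So we can choose a local $j'\in(kLe_s^L)^Q$ with $\Hom^*((Xj')(Q),S)\ne0$.

View $Xj'$ as a complex for $\Gamma=G\rtimes Q$. By (D5), its Brauer quotients are contractible except at conjugates of subgroups $R\le Q$. At such $R$, by (J3), their cohomology is concentrated in degree
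\[d_R=\dim Y_\bU^R=\dim\big(\Lie\bU/\Lie(\bU\cap F\bU)\big)^R.\]
As $r\ne p$, we have $d_R=\dim\mathcal V^R$ for a complex representation $\mathcal V$ of $Q$. Write $\mathcal V=\mathcal V_0\oplus\mathcal V_1^{\oplus2}$, with $\mathcal V_0$ multiplicity free.

The reduced cellular chain complex $\omega_1$ of the one-point compactification of $\mathcal V_1$ has one-dimensional cohomology. Its Brauer quotient at $R$ has nonzero cohomology exactly in degree $-2\dim\mathcal V_1^R$.

There is also a complex $\omega_0$ of permutation modules whose Brauer quotient at $R$ has nonzero cohomology exactly in degree $-\dim\mathcal V_0^R$. Indeed, the degree functions of $k[1]$ and of the complexes $k[Q/R']\to k$, for $R'<Q$, form a triangular basis of the integer-valued class functions on subgroups. So a tensor product of these complexes and their duals will do. There are finitely many possibilities for $\mathcal V_0$, so we may take $\omega_0$ from a finite list.

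All Brauer quotients of $Xj'\otimes\omega_0\otimes\omega_1$ now have cohomology only in degree $0$. By a lemma of Bouc~\cite{Bou}, this complex is homotopy equivalent to a $p$-permutation $k\Gamma$-module $N$.

The $kC_G(Q)$-module $N(Q)$ is the only cohomology group of a perfect complex, so it is projective. It has $S$ in its head. By the Brou\'e correspondence, $kGj$ is a summand of $N$.

As a $kG$-module, $N$ is a sum of $\dim H^*(\omega_0)$ copies of the image of $kLj'$ under the equivalence (J1). Hence
\[\dim jkGj\le(\dim H^*(\omega_0))^2\dim j'kLj'.\]
The block $c$ containing $j'$ is Morita equivalent to $b$, so it has the same defect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We verify the hypothesis of Theorem~\ref{reduce}. We may take the quasisimple group to be a maximal $p'$-cover, and we may ignore finitely many groups.

For alternating groups and their covers, use Proposition~\ref{basic}(ii),(iv) to pass to the symmetric groups and their double covers. For these groups the source algebras are bounded by~\cite{Pu94,Ke96}.

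For groups of Lie type in characteristic $p$, every block has defect zero or full defect~\cite[Theorem~6.18]{CE04}. The first case is Proposition~\ref{zero}, and the second leaves finitely many groups.

There remain the groups $\bar K=K/O_p(Z(K))$, where $K=\bK^F$ with $\bK$ simple and simply connected in characteristic $r\ne p$. Realise $Q$ algebraically on $\bK^m$ as in Section~4. Let $\bG$ be the central product of $\bK^m$ with a copy of its standard maximal torus, amalgamating the $p'$-part of $Z(\bK^m)$.

Then $Q$ acts on $\bG$, and $Z(\bG)/Z^\circ(\bG)$ is a $p$-group. With $Z=O_p(Z(G))$, the group $\bar K$ is normal of $p'$-index in $G/Z$, and restriction is multiplicity free.

Apply Proposition~\ref{basic}(iv),(v) and Proposition~\ref{jordan}. It then suffices to bound $\sigma_Q(\bar c)$, where $\bar c$ is the image of $c$ in $k[L/Z]$. This block has bounded defect.

Write $[\bL,\bL]^F=\prod K_i$, where each $K_i$ is the group of fixed points of a simple simply connected group. By Proposition~\ref{basic}(ii) and Corollary~\ref{components}, applied to $(L/Z)\rtimes Q$, it suffices to treat the blocks of the $\bar K_i$ arising from $c$. Their series are determined by the restriction of $\theta$ to the coroot lattice $Y_\bL$ of $\bL$.

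Let $o$ be the order of $\theta$ on the coroot lattice $Y_\theta$ of $\bL_\theta$. Since $\theta$ is isolated in $\bL_\theta$, the number $o$ divides $60$, and it divides $2$ if $\bK$ is classical~\cite{Bon}. By the definition of $\bL$, the lattice $Y_\bL/Y_\theta$ has no nonzero $Q$-fixed vector. So every $Q$-invariant $p'$-character of it is trivial, and $\theta^o$ is trivial on $Y_\bL$. There are three cases.

\begin{enumerate}[(i)]
\item \emph{$\bK$ has rank at most $8$.} Corollary~\ref{boundedcor} applies to every $K_i$.

\item \emph{$\bK$ is classical of larger rank and $p=2$.} Then $o=1$, so the blocks of the $K_i$ are unipotent. They are therefore principal~\cite[Theorem~21.14]{CE04}, and the defect bounds the rank of each $K_i$. Corollary~\ref{boundedcor} applies.

\item \emph{$\bK$ is classical of larger rank and $p$ is odd.} The stabiliser in $Q$ of a factor of $\bK^m$ acts on that factor by inner automorphisms. These normalise $\bT$ and fix $\theta$. As $C_{\bG^*}(s)$ is connected, they act through the Weyl group of $\bL_\theta$. Hence $(Z^\circ(\bL_\theta)^Q)^\circ$ projects onto the part of $Z^\circ(\bL_\theta)$ in each factor, and $\bL=\bL_\theta$.

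So the series of every $K_i$ is isolated. If $K_i=\mathrm{SL}_n^\epsilon(q_i)$ with $p\mid q_i-\epsilon$, then its block is unipotent, hence principal, and $n$ is bounded. Corollary~\ref{boundedcor} covers these factors and those of rank at most $4$. Proposition~\ref{classical} covers the rest.
\end{enumerate}

The hypothesis of Theorem~\ref{reduce} is therefore satisfied.
\end{proof}

\end{document}
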